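# The André–Christol conjecture for Picard–Fuchs equations of abelian type

Claude

*Autonomous unpublished manuscript*

## Abstract

A conjecture of André and Christol predicts that a solution of a linear differential equation at an ordinary point is algebraic if only finitely many primes divide the denominators of its Taylor coefficients. We prove this, for all initial conditions and in the stronger form proposed by Lam and Litt, for Picard–Fuchs equations of abelian type. These include the equations of all families of abelian varieties, K3 surfaces and cubic fourfolds. The main step is a semistability theorem for the conjugate filtrations of an abelian variety, averaged over the primes. It also shows that the Hasse–Witt matrices of an abelian variety of dimension $g$ over a number field have average rank at least $g/2$.

**Keywords:** Picard–Fuchs equation, algebraic solutions, conjugate filtration, interpolation determinants, Hasse–Witt matrix

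## Introduction

By a theorem of Eisenstein, only finitely many primes divide the denominators of an algebraic power series over a number field. The converse fails for solutions of linear differential equations, as $\sum\binom{2n}{n}^2t^n$ shows. In this example the origin is a singular point of the equation. André and Christol conjectured that the converse holds at every ordinary point ([Ch86], [An04], cf. [BCR24]). Lam and Litt [LL25] proposed a stronger form, in which the prime $p$ is excluded only from the first $\omega(p)$ denominators, where $\omega(p)/p\to\infty$.

The conjecture concerns a single solution, whereas the $p$-curvature conjecture, which Katz [Ka72] proved for Picard–Fuchs equations, concerns all solutions at once. Lam and Litt proved their conjecture for Picard–Fuchs equations when the initial condition is a cycle class, and in some further cases. We allow every initial condition. Our main result is the following (Theorem 3.2 and Corollary 3.8).

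> *Consider the Picard–Fuchs equation of a smooth projective family over a number field, at an algebraic point $s$. Assume that the equation is of abelian type, or that an algebraic correspondence embeds the cohomology of the fibre at $s$ in that of an abelian variety. Then there is a constant $\kappa$ with the following property. A solution at $s$ is algebraic if its first $\kappa p$ coefficients are $p$-integral for almost all $p$.*

The first alternative covers every smooth fibre in a family of abelian varieties, K3 surfaces or cubic fourfolds. The second covers the Fermat point in any family of hypersurfaces. We do not prove the conjecture for general Picard–Fuchs equations.

Following Katz, and Lam and Litt, we compare the Hodge filtration with the conjugate filtration in characteristic $p$. An integral solution forces its initial value into a low step of the conjugate filtration. By the algebraicity theorems of Chudnovsky–Chudnovsky, André and Bost ([CC85], [An04], [Bo01]), no non-zero class in $H^1_{dR}$ of an abelian variety lies in the lowest step for almost all $p$. Herblot [He12] and Tang [Ta18] have versions of these theorems for sets of primes of large density.

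For a general family the relevant step depends on $p$, and we need a sharp inequality instead. We prove that *a non-zero tensor in $(H^1_{dR})^{\otimes M}$ has conjugate weight at least $M/2$ on average over the primes* (Theorem 2.1). The proof uses an interpolation determinant in the sense of Laurent [La94], with one row for every derivative up to a given order. This set of rows is invariant under coordinate changes, so we can choose different coordinates at each prime.

A special case is the bound $g/2$ for the average rank of the Hasse–Witt matrix (Corollary 2.9). Ogus's method [Og82] gives infinitely many primes of $p$-rank at least $\min(g,2)$. We know of no earlier bound for the Hasse–Witt rank that holds for all abelian varieties and grows with $g$.

### Structure of the paper

Section 1 fixes the notation and states the results we quote. Section 2 proves the inequality, first for subspaces of $H^1_{dR}$ and then for tensors. Section 3 applies it to Picard–Fuchs equations and lists examples.

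## 1 Background on integral solutions and the conjugate filtration

Throughout, $K\subset\mathbb C$ is a number field, which we enlarge when necessary. We write $\mathfrak p$ for a prime of $K$, $p$ for its residue characteristic and $W$ for the ring of integers of $K_{\mathfrak p}$. "Almost all" means all but finitely many. Varieties, maps and subspaces over $K$ are spread out over the integers, so they can be reduced modulo almost all $\mathfrak p$.

### 1.1 Integral solutions

Let $S$ be a smooth geometrically connected curve over $K$, and let $t$ be a local parameter at $s\in S(K)$. Let $\mathcal M$ be a vector bundle with connection on $S$. For $v\in\mathcal M_s$ we denote by $\hat v$ the formal horizontal section with $\hat v(0)=v$.

**Definition 1.1.** Let $\kappa\ge1$ be an integer. The vector $v$ is *$\kappa$-integral* if, in a local basis of $\mathcal M$, the series $\hat v$ is $\mathfrak p$-integral modulo $t^{\kappa p}$ for almost all $\mathfrak p$.

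**Remark 1.2.** By Eisenstein's theorem this does not depend on $t$ or on the basis, and it is preserved by morphisms of connections and by étale pullback. The hypothesis of André and Christol, and that of Lam and Litt, each imply that $v$ is $\kappa$-integral for every $\kappa$.

### 1.2 The conjugate filtration

**Notation 1.3.** Let $A$ be an abelian variety of dimension $g$ over $K$, and let $H=H^1_{dR}(A/K)$. For almost all $\mathfrak p$ we have a lattice $H_W$ with crystalline Frobenius $\varphi$. We denote by $C_{\mathfrak p}\subset H_W/pH_W$ the space of classes that are exact locally in the Zariski topology. It has dimension $g$, and its preimage in $H_W$ is $\varphi(H_W)$ (cf. [Ka72], [Ma73]).

**Definition 1.4.** For subspaces $C,E$ of a vector space $V$ put $d_C(E)=\dim E-\dim(E\cap C)$. For $0\ne w\in V^{\otimes M}$ let $\operatorname{wt}_C(w)$ be the least $a$ such that $w$ is a sum of pure tensors with at most $a$ factors outside $C$. For $E\subset H$ and $w\in H^{\otimes M}$ we write $d_{\mathfrak p}(E)$ and $\operatorname{wt}_{\mathfrak p}(w)$ for these invariants of the reductions, taken with $C=C_{\mathfrak p}$.

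**Definition 1.5.** The *mean* of a bounded function $\phi$ defined for almost all $\mathfrak p$ is
$$\mathbf M(\phi)=\liminf_{x\to\infty}\frac1{\log x}\sum_{p\le x}\frac{\log p}{p}\sum_{\mathfrak p\mid p}\frac{[K_{\mathfrak p}:\mathbb Q_p]}{[K:\mathbb Q]}\,\phi(\mathfrak p).$$

The mean is superadditive and does not change when $K$ is enlarged. Mertens' theorem gives $\mathbf M(1)=1$.

### 1.3 Results from the literature

**Theorem 1.6** (Serre [Se79], Philippon [Ph86]). *A connected commutative algebraic group $G$ over $K$ has an embedding in a projective space with the following properties.*

1. *At every archimedean place, the exponential map is given by entire functions $\Theta_i$ without common zeros, with $\log|\Theta_i(z)|\le c(1+\|z\|^2)$.*
2. *Let $\mathfrak w\subset\operatorname{Lie}G$ be a subspace. Suppose that a form of degree $D\ge1$ is non-zero on $G$ and vanishes to order $T$ along $\mathfrak w$ at the origin. Then there is a connected algebraic subgroup $G'\subsetneq G_{\mathbb C}$ with*
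$$T^{\dim\mathfrak w-\dim(\mathfrak w\cap\operatorname{Lie}G')}\le c\,D^{\dim G-\dim G'}.$$

*The constant $c$ does not depend on the form, on $D$ or on $T$.*

In the next two theorems $f:X\to S$ is smooth and projective. We write $\mathcal M$ for its relative de Rham cohomology in degree $m$, with the Gauss–Manin connection and the Hodge filtration $F^\bullet$.

**Theorem 1.7** (Deligne [De71], [De87]).

1. *The local system $R^mf_*\mathbb C$ is a direct sum of complex subvariations of Hodge structure that are irreducible as local systems.*
2. *The monodromy invariants in $H^m(X_s)$ are the image of the cohomology of any smooth compactification of $X$.*

**Theorem 1.8.** *The following hold for almost all $\mathfrak p$.*

1. (Mazur [Ma73], cf. [BO78, §8], [Fa89]) *Extend the Frobenius $\sigma$ of $W$ to $W[[t]]$ by $t\mapsto t^p$. There is a horizontal $\sigma$-linear map $\Phi$ on $\mathcal M\otimes W[[t]]$, which at $t=0$ is the crystalline Frobenius $\varphi$ of $X_s$. If $(b_i)$ is a basis adapted to $F^\bullet$, with $b_i$ of Hodge index $h_i$, then $(p^{-h_i}\Phi b_i)$ is again a basis.*
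2. (Ogus [Og82], Blasius [Bl94]) *A given Hodge class on an abelian variety is fixed by the Tate-twisted crystalline Frobenius. Here $K$ is taken so large that the de Rham component of the class is defined over $K$.*

## 2 Calculations for the conjugate filtration with an interpolation determinant

We keep Notation 1.3. The goal of this section is the following inequality.

**Theorem 2.1.** *Every non-zero $w\in H^{\otimes M}$ satisfies $\mathbf M(\operatorname{wt}_{\mathfrak p}(w))\ge M/2$.*

Most of the work goes into the corresponding statement for subspaces.

**Proposition 2.2.** *Every subspace $E\subset H$ satisfies $\mathbf M(d_{\mathfrak p}(E))\ge\frac12\dim E$.*

### 2.1 A non-zero determinant

**Notation 2.3.** Assume for now that $A$ is geometrically simple and that $e=\dim E\ge1$.

The space $H$ classifies extensions of $A$ by $\mathbb G_a$ with an invariant flat connection [MM74]. A basis of $E$ therefore gives a commutative extension $G$ of $A$ by $\mathbb G_a^e$, together with a subspace $\mathfrak w\subset\operatorname{Lie}G$ that maps isomorphically to $\operatorname{Lie}A$.

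Over an affine neighbourhood $U$ of $0\in A$ we write $G|_U=U\times\mathbb A^e$, with coordinates $Y_1,\dots,Y_e$ vanishing at the origin. The invariant foliation defined by $\mathfrak w$ is then given by $dY_j=\omega_j$, where $\omega_1,\dots,\omega_e$ are closed forms on $U$ representing the basis of $E$.

Let $t_1,\dots,t_g\in K(A)$ be local parameters at $0$. Let $\partial_1,\dots,\partial_g$ be the commuting derivations of $K(G)$ that lift the $\partial/\partial t_i$ along the foliation. Write $\omega_j=dy_j$ with $y_j\in K[[t_1,\dots,t_g]]$, and put $\eta_j=y_j(t+h)-y_j(t)$. For a polynomial $P(t,Y)$, Taylor's formula reads
$$\sum_\alpha\frac{\partial^\alpha P}{\alpha!}\,h^\alpha=P(t+h,\,Y+\eta).\tag{1}$$

In what follows $D$ is a large integer. Implied constants depend only on the data just chosen.

**Lemma 2.4.** *A non-zero polynomial $P(t,Y)$ of degree at most $D$ vanishes at the origin to order $O(D^{1+e/g})$ along $\mathfrak w$.*

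*Proof.* The functions $t_i$ and $Y_j$ are quotients of forms with a common denominator $Q$ that does not vanish at the origin. So $Q^DP$ is a form of degree $O(D)$, and Theorem 1.6(2) provides a subgroup $G'$. Since $A$ is simple, there are two cases.

If $G'\subset\mathbb G_a^e$, then $\mathfrak w\cap\operatorname{Lie}G'=0$, and so $T^g=O(D^{g+e})$.

Otherwise $G'$ maps onto $A$, and $G/G'$ is a non-zero vector group. We claim that $\mathfrak w$ maps onto its Lie algebra. If not, there is a non-zero homomorphism $G\to\mathbb G_a$ that is constant on the leaves. It is non-zero on $\mathbb G_a^e$, so it trivializes the extension with connection belonging to a non-zero element of $E\otimes\mathbb C$. This is impossible. Hence the two exponents in Theorem 1.6(2) are equal and positive, and $T=O(D)$. ∎

**Lemma 2.5.** *There is a constant $c>0$ with the following property. Put $L=\lfloor cD^{1+e/g}\rfloor$ and $N=\binom{L+g}{g}$. Then there are monomials $P_1,\dots,P_N$ in $t,Y$ of degree at most $D$ such that*
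$$\Delta=\det\Big(\frac{\partial^\alpha P_j}{\alpha!}\Big)_{|\alpha|\le L,\ 1\le j\le N}$$
*is a non-zero element of $K(G)$.*

*Proof.* Let $\mathbf P$ be the vector of all $R=\binom{D+g+e}{g+e}$ monomials of degree at most $D$. Give $\mathbb N^g$ the graded lexicographic order. Let $\Gamma$ be the set of $\alpha$ for which $\partial^\alpha\mathbf P$ is not a $K(G)$-linear combination of the $\partial^\beta\mathbf P$ with $\beta<\alpha$. Differentiating a relation shows that the complement of $\Gamma$ is stable under addition of elements of $\mathbb N^g$.

By Lemma 2.4 there is $T=O(D^{1+e/g})$ such that the vectors $\partial^\alpha\mathbf P$ with $|\alpha|\le T$ have rank $R$ at the origin. They then have rank $R$ over $K(G)$. Hence $|\Gamma|=R$ and $\Gamma\subset[0,T]^g$.

At most $gL(T+1)^{g-1}$ points of this cube have a coordinate less than $L$. For small $c$ this number is less than $R$. So $\Gamma$ contains a point with all coordinates at least $L$, and therefore contains every $\alpha$ with $|\alpha|\le L$. The corresponding $N$ rows are linearly independent, and we take a non-zero minor. ∎

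We will use the identity
$$\sum_{|\alpha|\le L}\alpha_i=\frac{NL}{g+1}\qquad(1\le i\le g).\tag{2}$$

### 2.2 Proof of the inequality for subspaces

The next lemma is the reason for taking all derivatives up to order $L$.

**Lemma 2.6.** *Consider a field with a valuation $\nu$ such that $\nu(p)=1$. Let $\Lambda$ be the ring of series $\sum c_\alpha h^\alpha$ in $h_1,\dots,h_g$ with $\nu(c_\alpha)\ge-2|\alpha|/p^2$. Let $d\le g$, and let $\zeta_1,\dots,\zeta_d$ be integral series without constant term. For any $N$ elements of $\Lambda[\zeta_1^p/p,\dots,\zeta_d^p/p]$, the determinant of their coefficients in degrees at most $L$ has valuation at least*
$$-NL\Big(\frac{d}{(g+1)p}+\frac2{p^2}\Big).$$

*Proof.* Suppose first that $\zeta_i=h_i$. Then the row with index $\alpha$ has valuation at least $-(\alpha_1+\dots+\alpha_d)/p-2|\alpha|/p^2$, and the claim follows from (2).

An invertible integral change of coordinates preserves $\Lambda$ and multiplies the determinant by a unit. So the claim holds whenever the $\zeta_i$ are part of an integral coordinate system.

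In general, write the $N$ elements as polynomials over $\Lambda$ in the $\zeta_i^p/p$. Replace $\zeta_i$ by $\zeta_i+\xi h_i$, where $\xi$ is an indeterminate with the Gauss valuation. Together with $h_{d+1},\dots,h_g$ these series form an integral coordinate system, because their Jacobian at $0$ is monic in $\xi$. The determinant is now a polynomial in $\xi$ all of whose coefficients satisfy the bound. Put $\xi=0$. ∎

On a smooth compactification of $G$, the function $\Delta$ has poles only along a fixed divisor, and they have order $O(NL)$. So $\Delta$ vanishes to order $O(NL)$ at the origin. In its expansion in $K[[t,Y]]$ we fix a non-zero coefficient $\delta$ of degree $O(NL)$.

Call $\mathfrak p$ *good* if it is unramified, the data in Notations 1.3 and 2.3 have good reduction at $\mathfrak p$, and the $\omega_j$ have coefficients in $W[[t_1,\dots,t_g]]$. Almost all primes are good. All absolute values are normalized to extend the usual ones on $\mathbb Q$.

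**Lemma 2.7.** *The quantity $\frac1{NL}\log|\delta|$ has the following upper bounds.*

| | Place | Upper bound |
|---|---|---|
| (a) | archimedean | $-\frac{g}{2(g+1)}\log\frac LD+O(1)$ |
| (b) | finite, not good | $O(1)$ |
| (c) | good, $p>L$ | $0$ |
| (d) | good | $\frac DL\log L$ |
| (e) | good | $\big(\frac{d_{\mathfrak p}(E)}{(g+1)p}+\frac2{p^2}\big)\log p$ |

*Proof.* In cases (a) and (b) it suffices, by Cauchy's inequality, to prove the bound for $\Delta$ on a fixed small polydisc around the origin.

(a) Let $x=\exp(z_0)$ lie in this polydisc, and parametrize its leaf by $\exp(z_0+z)$ with $z\in\mathfrak w$. By Theorem 1.6(1), on the leaf we have $P_j=\Psi_j/q^D$. Here $q$ and $\Psi_j$ are entire, $\log|q(0)|=O(1)$, and
$$\log|\Psi_j(z)|\le O\big(D(1+\|z\|^2)\big).$$

Multiplication by $q^D$ and the passage from the coordinates $h$ to $z$ are block triangular on jets of order $L$. They change $\log|\Delta(x)|$ by $O(NL)$. It remains to estimate the determinant of the Taylor coefficients of the $\Psi_j$.

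On the polydisc of radius $\rho=\sqrt{L/D}$, Cauchy's inequality bounds the coefficient of $z^\alpha$ by $e^{O(L)}\rho^{-|\alpha|}$. By (2) the determinant is at most $N!\,e^{O(NL)}\rho^{-gNL/(g+1)}$. Since $\log N!=O(NL)$, this proves (a).

(b) For a fixed small radius $\rho\le1$, the $\eta_j$ converge and are bounded by $1$ when all variables are bounded by $\rho$. By (1) the entries of $\Delta$ are then bounded by $\rho^{-L}$.

Now let $\mathfrak p$ be good. We use the Gauss valuation $\nu$ of $W[[t,Y]]$, extended to an algebraic closure of its fraction field. Write $\eta_j=\sum\eta_{j,\alpha}h^\alpha$. The derivatives $\partial\eta_j/\partial h_i$ are integral, so
$$\nu(\eta_{j,\alpha})\ge-\nu\big(\gcd(\alpha_1,\dots,\alpha_g)\big).\tag{3}$$

(c), (d) For $|\alpha|\le L$, inequality (3) gives $|\eta_{j,\alpha}|\le L$, and it gives $|\eta_{j,\alpha}|\le1$ if $p>L$. Each $P_j$ has degree at most $D$, so both bounds follow from (1).

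(e) Let $d=d_{\mathfrak p}(E)$, so that $d\le g$. After a change of basis in $\mathrm{GL}_e(W)$, the forms $\omega_j$ with $j>d$ reduce into $C_{\mathfrak p}$. The series (1) are still polynomials in the new $\eta_j$ with integral coefficients.

The terms of $\eta_j$ with $p\nmid\gcd(\alpha)$ are integral. Those with $\nu(\gcd(\alpha))=n\ge2$ lie in $\Lambda$, because $n\le2p^{n-2}\le2|\alpha|/p^2$. It remains to consider the terms with $\nu(\gcd(\alpha))=1$.

For $j>d$ the form $\omega_j$ is the differential of an integral series plus $p$ times an integral closed form. Applying (3) to the latter shows that the remaining terms are integral. Hence $\eta_j\in\Lambda$.

For $j\le d$ the remaining terms have the form $\frac1p\sum_{\beta\ne0}a_\beta h^{p\beta}$ with integral $a_\beta$. Put $\zeta_j=\sum a_\beta^{1/p}h^\beta$. Then $\eta_j\in\zeta_j^p/p+\Lambda$.

By (1), Lemma 2.6 now applies to $\Delta$. ∎

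*Proof of Proposition 2.2.* First let $A$ be geometrically simple. We may assume $e\ge1$. Write $d_p$ for the weighted average of $d_{\mathfrak p}(E)$ over $\mathfrak p\mid p$, as in Definition 1.5.

We apply the product formula to $\delta$, using (d) for $p\le L/D$ and (e) for $L/D<p\le L$. The primes $p\le L/D$ contribute $O(1)$, since there are $O(L/(D\log L))$ of them. We obtain
$$\sum_{L/D<p\le L}d_p\frac{\log p}p\ \ge\ \frac g2\log\frac LD-O(1)\ =\ \frac e2\log D-O(1).$$

Put $\vartheta=e/(g+e)$. For large $x$ take $D=\lfloor x^{1-\vartheta}\rfloor$, so that $L\asymp x$ and $L/D\asymp x^\vartheta$. Mertens' theorem gives
$$\sum_{x^\vartheta<p\le x}\Big(d_p-\frac e2\Big)\frac{\log p}p\ \ge\ -O(1).$$
Summing this for $x,x^\vartheta,x^{\vartheta^2},\dots$ shows that the sum over all $p\le x$ is at least $-O(\log\log x)$. This proves the simple case.

In general we enlarge $K$ and replace $A$ by an isogenous product of geometrically simple varieties. For a product, $H=H_1\oplus H_2$ and $C_{\mathfrak p}$ splits accordingly. Therefore
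$$d_{\mathfrak p}(E)\ge d_{\mathfrak p}(E\cap H_1)+d_{\mathfrak p}(\operatorname{pr}_2E)$$
for almost all $\mathfrak p$, and we conclude by induction. ∎

### 2.3 From subspaces to tensors

This step follows Totaro's proof [To96] of the tensor product theorem of Faltings and Wüstholz [FW94], which rests on Kempf's optimal flags [Ke78]. We include the argument in the form we need.

**Lemma 2.8.** *Let $V$ be a vector space of dimension $n$, and let $0\ne w\in V^{\otimes M}$. There are a full flag $E_1\subset\dots\subset E_n$ and numbers $c_i\ge0$ with $\sum ic_i=M$ such that*
$$\operatorname{wt}_C(w)\ge\sum_ic_i\,d_C(E_i)\quad\text{for all subspaces }C\subset V.\tag{4}$$

*Proof.* For a basis $\mathbf b$ of $V$, let $\Pi_{\mathbf b}\subset\mathbb R^n$ be the convex hull of the multidegrees of the monomials that occur in $w$. Only finitely many polytopes arise. Choose $\mathbf b$ so that $\Pi_{\mathbf b}$ is as far from the origin as possible, and let $\lambda$ be its nearest point. Order the basis so that $\lambda_1\ge\dots\ge\lambda_n$, and put $\lambda_{n+1}=0$. Define $E_i=\langle b_1,\dots,b_i\rangle$ and $c_i=\lambda_i-\lambda_{i+1}$.

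The polytope $\Pi_{\mathbf b}$ lies in the half-space $\langle\lambda,\cdot\rangle\ge|\lambda|^2$. Let $\mathbf b'$ be another basis adapted to the flag. Each $b_i$ is a combination of the $b_j'$ with $j\le i$, so $\Pi_{\mathbf b'}$ lies in the same half-space. By the choice of $\mathbf b$ it contains a point of norm at most $|\lambda|$, and this point must be $\lambda$.

Given $C$, choose $\mathbf b'$ adapted both to the flag and to $C$. Put $\epsilon_i=0$ if $b_i'\in C$, and $\epsilon_i=1$ otherwise. Then
$$\operatorname{wt}_C(w)=\max_{\chi\in\Pi_{\mathbf b'}}\langle\epsilon,\chi\rangle\ \ge\ \langle\epsilon,\lambda\rangle=\sum_ic_i\,d_C(E_i).\qquad∎$$

*Proof of Theorem 2.1.* Apply Lemma 2.8 to $H\otimes\overline{\mathbb Q}$, and enlarge $K$ so that the $E_i$ are defined over it. In the Grassmannian of $g$-planes, spread out over the integers, the planes violating (4) form a constructible set. Its generic fibre is empty, so almost all of its fibres are empty. Hence $\operatorname{wt}_{\mathfrak p}(w)\ge\sum c_id_{\mathfrak p}(E_i)$ for almost all $\mathfrak p$. By Proposition 2.2 the mean is at least $\sum ic_i/2=M/2$. ∎

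### 2.4 The example of the Hasse–Witt matrix

For $E=H^0(A,\Omega^1)$, the intersection of the reduction of $E$ with $C_{\mathfrak p}$ is the kernel of the Cartier operator. So Proposition 2.2 has the following special case.

**Corollary 2.9.** *The rank of the Hasse–Witt matrix of $A$ modulo $\mathfrak p$ has mean at least $g/2$.*

**Example 2.10.** Let $A$ have complex multiplication with CM type $\Sigma$, and take $K$ Galois and large enough. At a prime with Frobenius element $\sigma$ the rank is $|\Sigma\cap\sigma\Sigma|$. By Chebotarev's theorem its mean is exactly $g/2$. So the constant $\frac12$ cannot be improved.

## 3 Integral solutions of Picard–Fuchs equations and consequences

We return to a smooth projective family $f:X\to S$, its Gauss–Manin connection $\mathcal M$ in degree $m$, and a point $s\in S(K)$. We show that a transcendental integral solution would give a tensor violating Theorem 2.1.

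### 3.1 The main theorem

**Definition 3.1.** The point $s$ is *abelian* if there are an abelian variety $A$ over $\overline{\mathbb Q}$, an integer $k$ and an algebraic correspondence that induces an injection $\gamma:H^m(X_s)\to H^{m+2k}(A)$.

**Theorem 3.2.** *Let $s$ be abelian. Then there is $\kappa\ge1$ such that $\hat v$ is algebraic for every $\kappa$-integral $v\in\mathcal M_s\otimes\overline{\mathbb Q}$.*

**Notation 3.3.** Let $Z$ be the centre of $\operatorname{End}(R^mf_*\mathbb Q)$. By Theorem 1.7(1) it is a product of number fields. We take $K$ Galois over $\mathbb Q$ and large enough for all the choices below. Then
$$\mathcal M=\bigoplus_{\tau:Z\to K}\mathcal M_\tau,\qquad\mathcal M_\tau=\mathcal V_\tau^{\oplus r_\tau},$$
where $Z$ acts on $\mathcal M_\tau$ through $\tau$, and the connections $\mathcal V_\tau$ are geometrically irreducible.

We choose the decomposition so that $F^\bullet$ is the direct sum of its restrictions to the summands. This is possible over $\mathbb C$ by Theorem 1.7(1), and hence over $\overline{\mathbb Q}$ by the Nullstellensatz.

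For $u$ in $\mathcal V_\tau$ we write $u^{(j)}$ for its copy in the $j$-th summand. Let $a_{\tau,j}$ be the smallest Hodge index occurring in this summand, and put $a_\tau=\sum_ja_{\tau,j}$. Finally, with $H=H^1_{dR}(A/K)$, we regard $\gamma$ as a map to $H^{\otimes(m+2k)}$.

The next lemma defines the constant in Theorem 3.2.

**Lemma 3.4.** *There is $\kappa\ge1$ such that, for all $\tau$ and $j$, the linear map*
$$u\longmapsto\hat u^{(j)}\bmod\big(F^{a_{\tau,j}+1},\,t^\kappa\big)$$
*is injective on $\mathcal V_{\tau,s}$, and remains injective modulo almost all $\mathfrak p$.*

*Proof.* The kernels decrease as $\kappa$ grows. Suppose that $u\ne0$ lies in all of them. Then $\hat u$ lies in a proper algebraic subbundle of $\mathcal V_\tau$. The rational sections of the dual bundle that annihilate $\hat u$ therefore form a non-zero proper subconnection, which contradicts irreducibility. The last assertion holds for any injective $K$-linear map. ∎

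**Lemma 3.5.** *For almost all $\mathfrak p$, the Frobenius $\varphi$ of $\mathcal M_s\otimes K_{\mathfrak p}$ normalizes $\operatorname{End}_\nabla(\mathcal M)\otimes K_{\mathfrak p}$. It maps the $\tau$-component onto the $\sigma\tau$-component, where $\sigma\in\operatorname{Gal}(K/\mathbb Q)$ is the Frobenius element of $\mathfrak p$.*

*Proof.* Hard Lefschetz and Poincaré duality identify $\operatorname{End}H^m(X_s)$ with a Tate twist of $H^m(X_s)^{\otimes2}$. Apply Theorem 1.7(2) to a smooth projective compactification of $X\times_SX$, which has good reduction at almost all $\mathfrak p$. It shows that the horizontal endomorphisms are stable under Frobenius and form a Hodge substructure.

The circle group acts on this substructure by algebra automorphisms. It acts trivially on $Z\otimes\mathbb R$, which has only finitely many automorphisms. So every $z\in Z$ is a Hodge class, and $(\gamma\otimes\gamma)(z)$ is a Hodge class on $A\times A$. By Theorem 1.8(2) and the injectivity of $\gamma$, the Frobenius commutes with $Z$. Since it is $\sigma$-linear, the second assertion follows. ∎

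**Proposition 3.6.** *Let $0\ne v\in\mathcal V_{\tau,s}$ and $r=r_\tau$. Consider the antisymmetrized tensor*
$$w=\gamma v^{(1)}\wedge\dots\wedge\gamma v^{(r)}\in H^{\otimes r(m+2k)}.$$
*For almost all $\mathfrak p$ the following holds. If $\hat v$ is $\mathfrak p$-integral modulo $t^{\kappa p}$, then*
$$\operatorname{wt}_{\mathfrak p}(w)\le a_{\sigma^{-1}\tau}+rk.$$

*Proof.* Put $\tau'=\sigma^{-1}\tau$ and $a_j=a_{\tau',j}$. The local systems belonging to $\tau$ and $\tau'$ are conjugate, so $r_{\tau'}=r$.

Let $B$ be the $W$-span of $v^{(1)},\dots,v^{(r)}$. We may assume that $B$ is saturated in the lattice of $\mathcal M_s$. By hypothesis, the horizontal section through any element of $B$ is integral modulo $t^{\kappa p}$.

The space $B[1/p]$ is stable under the horizontal endomorphisms. By Lemma 3.5, $\varphi^{-1}(B[1/p])$ is an $r$-dimensional subspace of the $\tau'$-component that is stable under the matrix algebra $M_r(K_{\mathfrak p})$. It is therefore spanned by the copies $u^{(1)},\dots,u^{(r)}$ of one vector $u\in\mathcal V_{\tau',s}\otimes K_{\mathfrak p}$. We scale $u$ so that it is integral and non-zero modulo $p$.

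Choose a basis $(b_i)$ adapted to $F^\bullet$ and to the decomposition into summands. By Theorem 1.8(1) the vectors $b_i'=p^{-h_i}\Phi b_i$ also form a basis. Write $\hat u^{(j)}=\sum_{i\in I_j}u_i(t)b_i$, where $I_j$ indexes the $j$-th summand of $\mathcal M_{\tau'}$. For almost all $\mathfrak p$ the $u_i$ are integral modulo $t^\kappa$.

Put $y_j=p^{-a_j}\varphi(u^{(j)})$. Since $\Phi$ is horizontal,
$$\hat y_j=p^{-a_j}\Phi(\hat u^{(j)})=\sum_{i\in I_j}p^{h_i-a_j}\,u_i^\sigma(t^p)\,b_i'.$$
All exponents $h_i-a_j$ are non-negative. So $\hat y_j$ is integral modulo $t^{\kappa p}$, and $y_j\in B$. By Lemma 3.4, $\hat y_j$ is non-zero modulo $(p,t^{\kappa p})$. The sets $I_j$ are disjoint, so these reductions are linearly independent over $W/p$.

The horizontal section through an element of $pB$ vanishes modulo $(p,t^{\kappa p})$. Hence the $y_j$ are linearly independent in $B/pB$, and they form a basis of $B$. Using $\varphi\gamma=p^k\gamma\varphi$, we find that, up to a unit,
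$$w=\gamma y_1\wedge\dots\wedge\gamma y_r=p^{-a}\,\varphi\big(\gamma u^{(1)}\wedge\dots\wedge\gamma u^{(r)}\big),\qquad a=a_{\tau'}+rk.$$

Write $H_W=C'\oplus C''$, where $C'$ lifts $C_{\mathfrak p}$. Then $\varphi(H_W)=C'\oplus pC''$. So the component of $w$ with $n$ factors in $C''$ is divisible by $p^{n-a}$, and it vanishes modulo $p$ for $n>a$. ∎

*Proof of Theorem 3.2.* Suppose that $v$ is $\kappa$-integral and that $\hat v$ is not algebraic. Enlarge $K$ so that $v$ is defined over it. The Gauss–Manin connection has regular singularities, so the summands with finite monodromy have only algebraic solutions. After projecting, we may therefore assume that $0\ne v\in\mathcal V_{\tau,s}$, where $\mathcal V_\tau$ has infinite monodromy.

Let $\Omega$ be the Galois orbit of $\tau$, and let $r=r_\tau$. The sum $\mathcal N=\bigoplus_{\tau'\in\Omega}\mathcal M_{\tau'}$ comes from a polarizable integral variation of Hodge structure of weight $m$. Its average Hodge index is therefore $m/2$. Its $r|\Omega|$ irreducible summands all have the same rank, so
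$$\frac1{|\Omega|}\sum_{\tau'\in\Omega}a_{\tau'}\ \le\ \frac{rm}2.\tag{5}$$

If equality held, each summand would have a single Hodge index, and the Hodge filtration of $\mathcal N$ would be horizontal. The monodromy would then preserve both a lattice and a positive definite form, so it would be finite. Hence (5) is strict.

By Chebotarev's theorem, $\sigma^{-1}\tau$ is equidistributed in $\Omega$ for the weights of Definition 1.5. Proposition 3.6 now gives
$$\mathbf M(\operatorname{wt}_{\mathfrak p}(w))\ \le\ \frac1{|\Omega|}\sum_{\tau'\in\Omega}a_{\tau'}+rk\ <\ \frac{r(m+2k)}2.$$
Since $w$ is a non-zero element of $H^{\otimes r(m+2k)}$, this contradicts Theorem 2.1. ∎

### 3.2 The case of equations of abelian type

**Definition 3.7.** A connection with regular singularities on $S$ is *of abelian type* if its local system, pulled back to some finite étale cover, embeds in a direct sum of tensor powers of $R^1\pi_*\mathbb C$ for an abelian scheme $\pi$.

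**Corollary 3.8.** *The conjecture of André and Christol, in the form of Lam and Litt, holds for every connection of abelian type on $S$, at every point of $S(\overline{\mathbb Q})$ and for every algebraic initial condition.*

*Proof.* By Remark 1.2 we may pass to the cover. Spreading out the abelian scheme and specializing preserves its local system, so we may assume that it is defined over a number field.

By the Künneth formula and the Riemann–Hilbert correspondence, our connection embeds in a sum of Gauss–Manin connections of fibre powers of the abelian scheme. Such an embedding exists over $\mathbb C$, and hence over $\overline{\mathbb Q}$. Every point is abelian for these families, so Theorem 3.2 applies. ∎

**Example 3.9.** The following equations are of abelian type, and so are their tensor products and symmetric powers. The Kuga–Satake construction is needed only for local systems, so its algebraicity plays no role.

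| Equation | Abelian scheme |
|---|---|
| $H^m$ of a family of abelian varieties | the family itself |
| $H^2$ of polarized K3 surfaces or hyperkähler varieties | Kuga–Satake ([De72], [An96]) |
| $H^4$ of cubic fourfolds | Kuga–Satake ([An96]) |
| irreducible Gauss equations with rational parameters | Jacobians of the curves in Euler's integral |

**Example 3.10.** The cohomology of a Fermat hypersurface comes from products of curves by algebraic correspondences [SK79]. So Theorem 3.2 applies at the Fermat point of any smooth one-parameter family of hypersurfaces, in every degree and dimension, whether or not the equation is of abelian type.

**Remark 3.11.** The proof also gives information about individual primes. Let $\mathcal M$ be $H^1$ of an abelian scheme, and assume that it is geometrically irreducible. Then $r=1$ and $a_\tau=k=0$. For $v\ne0$, Proposition 3.6 gives $\operatorname{wt}_{\mathfrak p}(v)=0$ at almost every prime where $\hat v$ is integral. By Theorem 2.1, the indicator function of the primes that occur in the denominators of $\hat v$ has mean at least $\frac12$.

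## Bibliography

- [An96] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. 305 (1996).
- [An04] Y. André, *Sur la conjecture des p-courbures de Grothendieck–Katz et un problème de Dwork*, in: Geometric Aspects of Dwork Theory, de Gruyter, 2004.
- [BCR24] A. Bostan, X. Caruso, J. Roques, *Algebraic solutions of linear differential equations: an arithmetic approach*, Bull. Amer. Math. Soc. 61 (2024).
- [Bl94] D. Blasius, *A p-adic property of Hodge classes on abelian varieties*, in: Motives, Proc. Sympos. Pure Math. 55, 1994.
- [BO78] P. Berthelot, A. Ogus, *Notes on Crystalline Cohomology*, Princeton, 1978.
- [Bo01] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).
- [CC85] D. V. Chudnovsky, G. V. Chudnovsky, *Applications of Padé approximations to the Grothendieck conjecture on linear differential equations*, in: Lecture Notes in Math. 1135, 1985.
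- [Ch86] G. Christol, *Fonctions hypergéométriques bornées*, Groupe de travail d'analyse ultramétrique 14 (1986/87).
- [De71] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [De72] P. Deligne, *La conjecture de Weil pour les surfaces K3*, Invent. Math. 15 (1972).
- [De87] P. Deligne, *Un théorème de finitude pour la monodromie*, in: Discrete Groups in Geometry and Analysis, Birkhäuser, 1987.
- [Fa89] G. Faltings, *Crystalline cohomology and p-adic Galois representations*, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins, 1989.
- [FW94] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).
- [He12] M. Herblot, *Algebraic points on meromorphic curves*, preprint, 2012.
- [Ka72] N. M. Katz, *Algebraic solutions of differential equations (p-curvature and the Hodge filtration)*, Invent. Math. 18 (1972).
- [Ke78] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
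- [La94] M. Laurent, *Linear forms in two logarithms and interpolation determinants*, Acta Arith. 66 (1994).
- [LL25] Y. H. J. Lam, D. Litt, *Algebraicity and integrality of solutions to differential equations*, arXiv:2501.13175.
- [Ma73] B. Mazur, *Frobenius and the Hodge filtration (estimates)*, Ann. of Math. 98 (1973).
- [MM74] B. Mazur, W. Messing, *Universal Extensions and One Dimensional Crystalline Cohomology*, Lecture Notes in Math. 370, 1974.
- [Og82] A. Ogus, *Hodge cycles and crystalline cohomology*, in: Lecture Notes in Math. 900, 1982.
- [Ph86] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).
- [Se79] J.-P. Serre, *Quelques propriétés des groupes algébriques commutatifs*, Astérisque 69–70 (1979).
- [SK79] T. Shioda, T. Katsura, *On Fermat varieties*, Tôhoku Math. J. 31 (1979).
- [Ta18] Y. Tang, *Cycles in the de Rham cohomology of abelian varieties over number fields*, Compos. Math. 154 (2018).
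- [To96] B. Totaro, *Tensor products in p-adic Hodge theory*, Duke Math. J. 83 (1996).
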